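\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CoInd}{CoInd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Fin}{\mathcal{F}\mathit{in}}
\newcommand{\OF}{\mathcal{O}_{\F}}
\newcommand{\MF}{\mathcal{M}_{\F}}
\newcommand{\GX}{\mathcal{G}_{\X}}
\newcommand{\GF}{\mathcal{G}_{\F}}
\newcommand{\xcd}[1]{\operatorname{#1 cd}}
\newcommand{\Fincd}{\xcd{\Fin}}
\newcommand{\Hcd}{\xcd{\mathcal{H}_{\Fin}}}
\newcommand{\Mcd}{\xcd{\mathcal{M}_{\Fin}}}
\newcommand{\Ocd}{\xcd{\mathcal{O}_{\Fin}}}
\newcommand{\uE}{\underline{\mathrm{E}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\sing}{\mathrm{sing}}

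\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Cor}[Lemma]{Corollary}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem*{ThmA}{Theorem \ref{thm:main}}
\newtheorem*{CorA}{Corollary \ref{cor:stable}}
\newtheorem*{ThmB}{Theorem \ref{thm:brown}}
\newtheorem*{ThmC}{Theorem \ref{thm:extensions}}
\theoremstyle{definition}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Question}[Lemma]{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\title[Mackey Dimension and Proper Actions]{Cohomological Dimension for Mackey Functors and Proper Actions on Contractible Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Mackey cohomological dimension of an arbitrary group equals its cohomological dimension relative to the finite subgroups, with no bound on the torsion, and that this invariant is subadditive under extensions. It is a lower bound for the dimension of a contractible proper $G$-CW-complex, and we show that the bound can be missed by an arbitrarily large amount. In particular, the weak form of Brown's question has a negative answer in every virtual cohomological dimension greater than one.
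\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a discrete group and write $n_G$ for the least dimension of a contractible $G$-CW-complex with finite stabilisers. Several algebraic invariants have been used to study $n_G$ and the classifying space for proper actions $\uE G$. The largest is the Bredon cohomological dimension $\Ocd G$, where $\Fin$ is the family of finite subgroups. Allowing as coefficients only Mackey functors, only cohomological Mackey functors, or only fixed point functors gives three more:
\[ \Fincd G \le \Hcd G \le \Mcd G \le \Ocd G. \]
The smallest is the relative cohomological dimension of Nucinkis \cite{Nuc99}. By work of Bouc \cite{Bouc} and Kropholler--Wall \cite{KW} it satisfies $\Fincd G \le n_G$.

Mart\'inez-P\'erez and Nucinkis proved that the first three invariants all equal $\vcd G$ when $G$ is virtually torsion-free \cite{MPN}. Degrijse showed that they agree whenever the chains of finite subgroups of $G$ have bounded length \cite[Theorem A]{Deg}. St.~John-Green then proved that $\Fincd G = \Hcd G$ for every group \cite[Theorem 6.2]{SJG}. Our first result extends his theorem from cohomological Mackey functors to all Mackey functors.

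\begin{ThmA}
For every group $G$, and over every commutative ring,
\[ \Fincd G = \Hcd G = \Mcd G. \]
\end{ThmA}

Nucinkis has asked whether $\Fincd G < \infty$ forces $\Ocd G < \infty$ \cite{Nuc00}, an algebraic form of the Kropholler--Mislin conjecture that $n_G < \infty$ forces $\Ocd G < \infty$. Degrijse raised the possibility that this implication already fails at one of the two intermediate invariants \cite[\S 1]{Deg}, and the theorem rules this out. It also answers \cite[Question 1.2(2)]{SJG}, which asks how $\Mcd G$ and $n_G$ are related. Together with a theorem of B\'arcenas, Degrijse and Patchkoria \cite{BDP}, it gives the analogue of the Kropholler--Mislin conjecture for proper $G$-spectra.

\begin{CorA}
For every group $G$ we have $\Mcd G \le n_G$. The least dimension of a stable model for $\uE G$ is $\Fincd G$, and so is finite whenever $n_G$ is.
\end{CorA}

The equalities do not extend to $\Ocd G$, by examples of Leary and Nucinkis \cite{LN}. Whether they extend to $n_G$ is, for virtually torsion-free groups, the weak form of Brown's question: is $n_G = \vcd G$? See \cite[VIII.11]{Brown} and \cite[Question 6.5]{SJG}. Leary and Petrosyan found Coxeter groups with $\vcd G = 2$ and $n_G = 3$ \cite[Theorem 1.3]{LP}. These groups do act properly on acyclic $2$-complexes, and the obstruction is special to dimension two. We know of no earlier example with $\vcd G \ge 3$, or with a gap larger than one. We obtain both, using a homological obstruction.

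\begin{ThmB}
Let $p$ be a prime and let $d$ and $m$ be natural numbers with $d \le m \le 3d/2$. There is a virtually torsion-free group $\Gamma$, with a cocompact $m$-dimensional model for $\uE \Gamma$, such that
\[ \Mcd \Gamma = \vcd \Gamma = d \quad \text{and} \quad n_\Gamma = m. \]
Moreover, every $\FF_p$-acyclic proper $\Gamma$-CW-complex has dimension at least $m$.
\end{ThmB}

In Section \ref{section:closure} we turn to extensions. Subadditivity of $\Fincd$ was known under the assumption that the middle group has finite dimension, see \cite[Theorem B]{Deg} and \cite[Corollary 4.2]{SJG2}. Whether finiteness passes to an overgroup of prime index is \cite[Question 6.11]{SJG}. We show that it does, so the assumption can be dropped.

\begin{ThmC}
For every extension $1 \to N \to G \to Q \to 1$,
\[ \Fincd G \le \Fincd N + \Fincd Q. \]
The same holds for $\Hcd$ and $\Mcd$.
\end{ThmC}

Our results do not decide the Kropholler--Mislin conjecture itself. In Theorem \ref{thm:brown} the gap grows only along with $d$, which leaves the following.

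\begin{Question}
Is $n_G$ bounded by a function of $\Fincd G$? Can it exceed $\frac32 \Fincd G$?
\end{Question}

\begin{Remark}
Sections \ref{section:prelim} and \ref{section:mackey} treat an arbitrary family of finite subgroups, and Theorem \ref{thm:formula} computes the Mackey dimension in that generality. In Corollary \ref{cor:stable} and in Sections \ref{section:brown} and \ref{section:closure}, dimensions are taken over $\ZZ$.
\end{Remark}

\section{Preliminaries}\label{section:prelim}

Fix a commutative ring $R$ and a family $\F$ of finite subgroups of $G$, closed under conjugation and passing to subgroups. We follow the notation of \cite{SJG}. Thus $[S,T]_{\mathfrak C}$ is a morphism group in a preadditive category $\mathfrak C$, a $\mathfrak C$-module is an additive contravariant functor from $\mathfrak C$ to $R$-modules, and $R[-,T]_{\mathfrak C}$ is the free module on the object $T$. We write $WK = N_GK/K$.

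\subsection{Mackey Functors}

The orbit category $\OF$ and the Mackey category $\MF$ have as objects the $G$-sets $G/H$ with $H \in \F$. The group $[S,T]_{\MF}$ is the Grothendieck group of diagrams of $G$-sets $S \leftarrow \Delta \rightarrow T$ in which $\Delta$ has finitely many orbits, and composition is by pullback. A Mackey functor $M$ is an $\MF$-module. It restricts to an $\OF$-module, and we write $H^*_{\OF}(G,M)$ for the resulting Bredon cohomology. By \cite[Theorem 3.8]{MPN},
\[ \xcd{\MF} G = \sup \{ j : H^j_{\OF}(G,M) \neq 0 \text{ for some Mackey functor } M \}. \]
The same formula with $M$ cohomological gives $\xcd{\mathcal H_\F} G$ \cite[\S 4]{SJG}.

Let $E$ be a model for the classifying space $E_\F G$. Then $H^*_{\OF}(G,M)$ is the cohomology of a complex with terms
\[ C^j(E,M) = \prod_e M(G/G_e), \]
where $e$ runs over orbit representatives of the $j$-cells. This complex is exact in $M$ and commutes with products. Each coordinate of a coboundary $\delta c$ depends on only finitely many coordinates of $c$.

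The next lemma is a form of the dual of Eklof's lemma. It replaces induction on the length of chains of finite subgroups.

\begin{Lemma}\label{lemma:filtration}
Let $M = M_0 \supseteq M_1 \supseteq \cdots$ be Mackey functors such that, for each object $S$, we have $M_i(S) = 0$ for all large $i$. If $H^j_{\OF}(G, M_i/M_{i+1}) = 0$ for all $i$, then $H^j_{\OF}(G,M) = 0$.
\end{Lemma}
\begin{proof}
Given a cocycle $z \in C^j(E,M)$, choose successively $c_i \in C^{j-1}(E,M_i)$ with
\[ z - \delta(c_0 + \dots + c_i) \in C^j(E,M_{i+1}). \]
In each coordinate only finitely many $c_i$ are non-zero, so $c = \sum_i c_i$ is a cochain. Each coordinate of $z - \delta c$ agrees with that of $z - \delta(c_0 + \dots + c_i)$ for large $i$, and is therefore zero.
\end{proof}

\subsection{\texorpdfstring{$\F$}{F}-Cohomology}

An $RG$-module is \emph{$\F$-projective} if it is a summand of a direct sum of modules induced from subgroups in $\F$. A resolution is \emph{$\F$-split} if the augmented complex is contractible over $RH$ for all $H \in \F$. Any two $\F$-split resolutions of $R$ by $\F$-projectives are chain homotopy equivalent. They define the groups $\F H^*(G,-)$, and their least length $\xcd{\F} G$ is the supremum of the degrees in which these functors are non-zero \cite{Nuc99}. The cellular chain complex $C_*(E;R)$ is such a resolution, since $E$ is $H$-equivariantly contractible for all $H \in \F$.

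For $K \in \F$ consider the family of subgroups of $WK$ given by
\[ \F_K = \{ L/K : K \le L \le N_GK, \ L \in \F \}. \]
The fixed set $E^K$ is a model for $E_{\F_K} WK$. So $C_*(E^K;R)$ is an $\F_K$-split resolution of $R$ by $\F_K$-projective $R[WK]$-modules.

For $R = \ZZ$ the following is \cite[Lemma 4.3]{Nuc00}.

\begin{Lemma}\label{lemma:weyl}
If $K \le G$ is finite then $\Fincd WK \le \Fincd G$.
\end{Lemma}
\begin{proof}
By the double coset formula, a $\Fin$-split resolution of $R$ by $\Fin$-projectives restricts to such a resolution for $N_GK$. Now take $K$-coinvariants. A module induced from a finite subgroup $L$ becomes a module induced from $LK/K$. If $K \le L$, a contraction over $L$ becomes a contraction over $L/K$.
\end{proof}

\subsection{The Burnside Ring}

Let $D$ be a finite group with Burnside ring $A(D)$. For a conjugation-invariant collection of subgroups $\X$, let $C_\X(D)$ be the group of conjugation-invariant integer valued functions on those subgroups of $D$ which lie in $\X$. The \emph{mark homomorphism} $A(D) \to C_\X(D)$ sends a finite $D$-set $\Delta$ to the function $K \mapsto |\Delta^K|$. We write $O^p(K)$ for the smallest normal subgroup of $K$ of $p$-power index, and call $K$ \emph{$p$-perfect} if $O^p(K) = K$. The facts below are classical, the last two being due to Dress \cite{Dress}.

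\begin{Lemma}\label{lemma:burnside}~
\begin{enumerate}
\item If $\X$ contains all subgroups of $D$, the mark homomorphism is injective and its cokernel is annihilated by $|D|$.
\item The marks of an element of $A(D)$ at $K$ and at $O^p(K)$ are congruent modulo $p$.
\item If $\X$ consists of the $p$-perfect subgroups, $A(D) \to C_\X(D)/p$ is surjective.
\end{enumerate}
\end{Lemma}
\begin{proof}
For (1) see \cite[Chapter 1]{tD}. For (2), the $p$-group $K/O^p(K)$ acts on $\Delta^{O^p(K)}$ with fixed set $\Delta^K$. For (3), given a $p$-perfect subgroup $J$, let $\tilde J/J$ be a Sylow $p$-subgroup of $N_DJ/J$. Every $p$-perfect subgroup of $\tilde J$ lies in $J$. Hence the mark of $D/\tilde J$ at a $p$-perfect subgroup $J'$ vanishes unless $J'$ is subconjugate to $J$, and its mark at $J$ is $|N_DJ : \tilde J|$. These marks form a triangular matrix whose diagonal entries are prime to $p$.
\end{proof}

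\section{Cohomological Dimension for Mackey Functors}\label{section:mackey}

Theorem \ref{thm:main} will be deduced from the following formula.

\begin{Theorem}\label{thm:formula}
For every group $G$, family of finite subgroups $\F$, and commutative ring $R$,
\[ \xcd{\MF} G = \sup_{K \in \F} \, \xcd{\F_K} WK. \]
\end{Theorem}

Write $n$ for the right hand side. We first prove that cohomology vanishes above degree $n$ for modules over an enlargement of $\MF$, then for torsion Mackey functors, and finally in general.

\subsection{Ghost Categories}

Let $\X \subseteq \F$ be closed under conjugation, and let $\X/G$ be a set of representatives of its conjugacy classes. By analogy with the ghost ring of the Burnside ring, let $\GX$ be the category with the same objects as $\MF$ and with
\[ [S,T]_{\GX} = \bigoplus_{K \in \X/G} \Hom_{\ZZ[WK]} \big( \ZZ[S^K], \ZZ[T^K] \big), \]
composed componentwise. The $WK$-orbits in $(G/H)^K$ correspond to the $H$-conjugacy classes of subgroups of $H$ that are conjugate to $K$ in $G$. Thus each $S^K$ has finitely many orbits, and $S^K$ is empty for all but finitely many $K \in \X/G$.

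Define $\mu_\X : \MF \to \GX$ to be the identity on objects, and to send the morphism $S \xleftarrow{\alpha} \Delta \xrightarrow{\beta} T$ to the maps
\[ \ZZ[S^K] \longrightarrow \ZZ[T^K], \qquad s \longmapsto \sum_{y \in \Delta^K, \ \alpha(y) = s} \beta(y). \]
The sums are finite since $\alpha$ has finite fibres. This is a functor because taking fixed points commutes with pullbacks.

\begin{Lemma}\label{lemma:marks}
On $[S,T]_{\MF}$, the functor $\mu_\X$ is isomorphic to the direct sum of the mark homomorphisms
\[ A(G_s \cap G_t) \longrightarrow C_\X(G_s \cap G_t), \]
where $(s,t)$ runs over representatives of the $G$-orbits in $S \times T$.
\end{Lemma}
\begin{proof}
A $G$-set over $S \times T$ is the same as a choice of a $(G_s \cap G_t)$-set, its fibre, for each representative $(s,t)$. This identifies $[S,T]_{\MF}$ with $\bigoplus A(G_s \cap G_t)$.

Since $S^K$ has finitely many orbits and finite stabilisers, taking matrices identifies the $WK$-maps $\ZZ[S^K] \to \ZZ[T^K]$ with the invariant functions on $S^K \times T^K$ that are supported on finitely many orbits. So $[S,T]_{\GX}$ is the group of $G$-invariant functions, supported on finitely many orbits, on
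\[ \{ (K,s,t) \in \X \times S \times T : K \le G_s \cap G_t \}. \]
Sorting these triples by the orbit of $(s,t)$ gives $\bigoplus C_\X(G_s \cap G_t)$. Finally, the value of $\mu_\X(S \leftarrow \Delta \to T)$ at $(K,s,t)$ is the number of $K$-fixed points in the fibre of $\Delta$ over $(s,t)$.
\end{proof}

For $K \in \X/G$ and an $R[WK]$-module $U$, define a $\GX$-module by
\[ U^\natural(S) = \Hom_{R[WK]} \big( R[S^K], U \big), \]
with morphisms acting through their $K$-components. As $R[S^K]$ is finitely generated, the functor $U \mapsto U^\natural$ preserves direct sums. The description by matrices in the last proof is equally valid over $R$, and shows that
\begin{equation}\label{eq:free}
R[-,T]_{\GX} \cong \bigoplus_{K \in \X/G} R[T^K]^\natural.
\end{equation}

\begin{Prop}\label{prop:ghost}
If $M$ is a $\GX$-module then $H^j_{\OF}(G, \Res_{\mu_\X} M) = 0$ for all $j > n$.
\end{Prop}
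\begin{proof}
For $K \in \X/G$ put $\Phi_K(U) = \Mor_{\GX}(U^\natural, M)$. This is an additive contravariant functor on all $R[WK]$-modules, taking direct sums to products. By \eqref{eq:free} and the Yoneda lemma, $M(T) \cong \prod_K \Phi_K(R[T^K])$, naturally with respect to $G$-maps of orbits $T$. Applying this to the orbits of cells of $E$ gives an isomorphism of cochain complexes
\[ C^*(E, \Res_{\mu_\X} M) \cong \prod_{K \in \X/G} \Phi_K \big( C_*(E^K;R) \big). \]
Since $\xcd{\F_K} WK \le n$, the complex $C_*(E^K;R)$ is chain homotopy equivalent over $R[WK]$ to one that vanishes above degree $n$. Additive functors preserve chain homotopy equivalences, so no factor has cohomology above degree $n$.
\end{proof}

\subsection{Torsion Mackey Functors}

Say that a Mackey functor $M$ is \emph{pointwise bounded} if each $M(S)$ is annihilated by a positive integer, which may depend on $S$. The use of $p$-perfect subgroups below is modelled on the theory for finite groups, see \cite{Dress} and \cite[\S\S 9--10]{TW}.

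\begin{Prop}\label{prop:torsion}
If $M$ is pointwise bounded then $H^j_{\OF}(G,M) = 0$ for all $j > n$.
\end{Prop}
\begin{proof}
Each $M(S)$ has only finitely many non-zero primary components, so $M$ is the product of its primary components. We may therefore fix a prime $p$ and assume that each $M(S)$ is annihilated by a power of $p$.

For $i \ge 0$ define
\begin{align*}
I_i(S,T) &= \{ f \in [S,T]_{\MF} : \mu_\F(f) \in p^i [S,T]_{\GF} \}, \\
M_i(S) &= \sum_T \sum_{f \in I_i(S,T)} \operatorname{im} \big( M(f) : M(T) \to M(S) \big).
\end{align*}
Each $I_i$ is a two-sided ideal of $\MF$, and a composite of morphisms from $I_1$ and $I_i$ lies in $I_{i+1}$. So $M = M_0 \supseteq M_1 \supseteq \cdots$ is a chain of Mackey functors, and $I_1$ acts as zero on each $M_i/M_{i+1}$.

Let $\X$ be the set of $p$-perfect subgroups in $\F$. By Lemmas \ref{lemma:marks} and \ref{lemma:burnside}(3), the maps
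\[ [S,T]_{\MF} \longrightarrow [S,T]_{\GX}/p \]
are surjective. By Lemma \ref{lemma:burnside}(2) their kernels are exactly the groups $I_1(S,T)$. Hence $M_i/M_{i+1}$ is the restriction of a $\GX$-module, and by Proposition \ref{prop:ghost} its cohomology vanishes above degree $n$.

To apply Lemma \ref{lemma:filtration}, it remains to show that $M_i(S) = 0$ for large $i$. Let $S = G/H$ and write $|H| = p^a b$ with $b$ prime to $p$. Let $i \ge a$ and $f \in I_i(S,T)$, say $\mu_\F(f) = p^i \varphi$. The order of each $G_s \cap G_t$ divides $|H|$, so Lemmas \ref{lemma:marks} and \ref{lemma:burnside}(1) give $f' \in [S,T]_{\MF}$ with $\mu_\F(f') = |H| \varphi$. The same lemmas show that $\mu_\F$ is faithful, so $bf = p^{i-a} f'$. Therefore
\[ b M_i(S) \subseteq p^{i-a} M(S). \]
The right hand side is zero for large $i$, and $b$ acts invertibly on $M(S)$.
\end{proof}

\subsection{Arbitrary Mackey Functors}

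\begin{Lemma}\label{lemma:counit}
Write $\mu = \mu_\F$. For every Mackey functor $M$, the counit
\[ \varepsilon : \Res_\mu \CoInd_\mu M \longrightarrow M \]
has pointwise bounded kernel and cokernel.
\end{Lemma}
\begin{proof}
At $S = G/H$, the map $\varepsilon$ is obtained by applying $\Mor_{\MF}(-,M)$ to the map of Mackey functors
\[ \mu : R[-,S]_{\MF} \longrightarrow \Res_\mu R[-,S]_{\GF}. \]
When $R = \ZZ$ this map is injective with cokernel annihilated by $|H|$, by Lemmas \ref{lemma:marks} and \ref{lemma:burnside}(1). So $\varphi \mapsto \mu^{-1}(|H|\varphi)$ is a map of Mackey functors in the other direction, and both composites are multiplication by $|H|$. This remains true after tensoring with $R$ and applying $\Mor_{\MF}(-,M)$. Thus $|H|$ annihilates the kernel and cokernel of $\varepsilon(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
Let $K \in \F$ and let $U$ be an $R[WK]$-module. Then
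\[ C^*(E, \Res_\mu U^\natural) \cong \Hom_{R[WK]} \big( C_*(E^K;R), U \big), \]
which computes $\F_K H^*(WK,U)$. Hence $\xcd{\MF} G \ge n$.

Conversely, let $M$ be a Mackey functor, let $\varepsilon : M' \to M$ be the map of Lemma \ref{lemma:counit}, and let $j > n$. There are exact sequences
\begin{gather*}
H^j_{\OF}(G, M') \longrightarrow H^j_{\OF}(G, \operatorname{im} \varepsilon) \longrightarrow H^{j+1}_{\OF}(G, \ker \varepsilon), \\
H^j_{\OF}(G, \operatorname{im} \varepsilon) \longrightarrow H^j_{\OF}(G, M) \longrightarrow H^j_{\OF}(G, \operatorname{coker} \varepsilon).
\end{gather*}
The term involving $M'$ vanishes by Proposition \ref{prop:ghost}, and the two right hand terms vanish by Proposition \ref{prop:torsion}. So $H^j_{\OF}(G,M) = 0$.
\end{proof}

\begin{Theorem}\label{thm:main}
For every group $G$, and over every commutative ring,
\[ \Fincd G = \Hcd G = \Mcd G. \]
\end{Theorem}
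\begin{proof}
Fixed point functors are cohomological Mackey functors, so $\Fincd G \le \Hcd G \le \Mcd G$. If $\F = \Fin$ then $\F_K$ is the family of all finite subgroups of $WK$. Theorem \ref{thm:formula} and Lemma \ref{lemma:weyl} therefore give $\Mcd G \le \Fincd G$.
\end{proof}

\begin{Cor}\label{cor:stable}
For every group $G$ we have $\Mcd G \le n_G$. The least dimension of a stable model for $\uE G$ is $\Fincd G$, and so is finite whenever $n_G$ is.
\end{Cor}
\begin{proof}
We have $\Fincd G \le n_G$ by \cite{Bouc,KW}. The least dimension of a stable model for $\uE G$ is $\Mcd G$ by \cite[Theorem 4.2]{BDP}. Now use Theorem \ref{thm:main}.
\end{proof}

\begin{Example}
For general families the Weyl groups in Theorem \ref{thm:formula} are needed. Let $G = C_6$, let $R = \ZZ$ and let $\F$ be the family of proper subgroups. Then $\ZZ$ is a summand of $\ZZ[G/C_2] \oplus \ZZ[G/C_3]$, so $\xcd{\F} G = 0$. However, for $K = C_2$ the family $\F_K$ contains only the trivial subgroup of $WK \cong C_3$, so $\xcd{\MF} G = \infty$.
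\end{Example}

\section{Contractible Proper Complexes}\label{section:brown}

The goal of this section is the theorem below.

\begin{Theorem}\label{thm:brown}
Let $p$ be a prime and let $d$ and $m$ be natural numbers with $d \le m \le 3d/2$. There is a virtually torsion-free group $\Gamma$, with a cocompact $m$-dimensional model for $\uE \Gamma$, such that
\[ \Mcd \Gamma = \vcd \Gamma = d \quad \text{and} \quad n_\Gamma = m. \]
Moreover, every $\FF_p$-acyclic proper $\Gamma$-CW-complex has dimension at least $m$.
\end{Theorem}

Fix $p$ and an infinite field $\KK$ of characteristic $p$. For a $\Gamma$-CW-complex $X$, let $X^\sing$ be the set of points with non-trivial stabiliser. As in \cite{LP}, we detect dimension using the pair $(\uE\Gamma, \uE\Gamma^\sing)$ and widen the gap by taking direct products. The new feature is that our finite subgroups are $p$-groups and the gap is visible in the same characteristic $p$. Smith theory then transfers it to every acyclic complex.

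\begin{Lemma}\label{lemma:smith}
Suppose that every finite subgroup of $\Gamma$ is a $p$-group. Let $X$ be a model for $\uE\Gamma$, and let $Y$ be a finite dimensional $\FF_p$-acyclic proper $\Gamma$-CW-complex. Then $C_*(X,X^\sing;\KK)$ and $C_*(Y,Y^\sing;\KK)$ are chain homotopy equivalent over $\KK\Gamma$.
\end{Lemma}
\begin{proof}
By Smith's theorem \cite[VII.10.5]{Brown}, $Y^H$ is $\FF_p$-acyclic for every finite subgroup $H$. So the Bredon chain complexes of $X$ and $Y$ are both free resolutions of the constant $\mathcal O_{\Fin}$-module $\underline{\KK}$, and are chain homotopy equivalent. Apply the additive functor that sends an $\mathcal O_{\Fin}$-module $M$ to the quotient of $M(\Gamma/1)$ by the images of all the $M(\Gamma/H)$ with $H \neq 1$.
\end{proof}

\subsection{A Cycle of Surface Groups}

Let $\Sigma = \langle a,b,a',b' \mid [a,b] = [a',b'] \rangle$ be the genus two surface group, with a fixed orientation. For a $\Sigma$-module $M$ we identify $H_2(\Sigma,M)$ with $M^\Sigma$ by Poincar\'e duality. We do the same for any group given with an isomorphism to $\Sigma$.

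With indices $i$ taken modulo $p+2$, let
\[ V = \langle c, a_i, b_i \mid [a_i,b_i] = c \text{ for all } i \rangle. \]
This is the amalgam of the $p+2$ free groups $A_i = \langle a_i,b_i \rangle$ over $C = \langle c \rangle$. Its presentation complex consists of $p+2$ one-holed tori glued along their boundaries, and is aspherical. Let $\iota_i : \Sigma \to A_i *_C A_{i+1} \le V$ be the isomorphism taking $a,b,a',b'$ to $a_i,b_i,a_{i+1},b_{i+1}$, and put
\[ \theta_i(x) = a_{i+2} \, \iota_i(x) \, a_{i+2}^{-1}. \]

\begin{Lemma}\label{lemma:free product}
The subgroups $\theta_i(\Sigma)$ generate their free product in $V$.
\end{Lemma}
\begin{proof}
Let $1 \neq x \in \Sigma$. We claim that $\theta_i(x)$ has a reduced form in the amalgam whose first and last syllables lie in $A_{i+2} \setminus C$. If $\iota_i(x) \notin C$ this is clear, since $\iota_i(x)$ has a reduced form with syllables in $A_i \setminus C$ and $A_{i+1} \setminus C$. If $\iota_i(x) \in C$ then $\theta_i(x) \in A_{i+2} \setminus C$, because the maximal cyclic subgroup $C$ of the free group $A_{i+2}$ is malnormal. By the claim, a product of such elements in which consecutive indices $i$ differ is reduced, and hence non-trivial.
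\end{proof}

\begin{Lemma}\label{lemma:relation}
For every $V$-module $M$, the kernel of the map
\[ \bigoplus_i M^{\theta_i(\Sigma)} = \bigoplus_i H_2(\theta_i(\Sigma), M) \longrightarrow H_2(V,M) \]
induced by the inclusions is $\{ (x, \dots, x) : x \in M^V \}$.
\end{Lemma}
\begin{proof}
Let $e_i$ be the $2$-cell given by the relation $[a_i,b_i] = c$. The presentation complex is aspherical and has no $3$-cells, so $H_2(V,M)$ is a subgroup of the chain group $\bigoplus_i e_i \otimes M$. Up to a sign independent of $i$, the class $y \in M^{\iota_i(\Sigma)} = H_2(\iota_i(\Sigma),M)$ maps to $(e_i - e_{i+1}) \otimes y$. Conjugation acts trivially on $H_*(V,M)$ \cite[III.8.1]{Brown}, so $x_i \in M^{\theta_i(\Sigma)}$ has the same image as $y_i = a_{i+2}^{-1} x_i \in M^{\iota_i(\Sigma)}$.

Thus $(x_i)$ is in the kernel if and only if $\sum_i (e_i - e_{i+1}) \otimes y_i = 0$, that is, if and only if all the $y_i$ are equal. In that case their common value $x$ is fixed by every $\iota_i(\Sigma)$, and hence by $V$, so $x_i = a_{i+2}x = x$ for all $i$. Conversely, if every $x_i$ equals some $x \in M^V$ then so does every $y_i$.
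\end{proof}

\subsection{A Group of Virtual Dimension Two}

Let $S$ and $T_j$, for $j \in \ZZ/p$, be copies of $\Sigma$, and let
\[ Z = S * T_1 * \dots * T_p. \]
Let $P = \langle t \rangle$ be cyclic of order $p$. It acts on $Z$ by fixing $S$ pointwise and taking each $T_j$ identically onto $T_{j+1}$. Put
\[ B = Z \rtimes P \cong (S \times P) * T_0. \]
Using Lemma \ref{lemma:free product}, embed $Z$ in $V$ by $\theta_0$ on $S$ and by $\theta_j$ on $T_j$ for $1 \le j \le p$. This leaves one surface group unused, namely $U = \theta_{p+1}(\Sigma)$. Define
\[ G = \big\langle V *_Z B, \ g \ \big| \ gUg^{-1} = T_0 \big\rangle, \]
the HNN extension in which $g$ respects the identifications of $U$ and $T_0$ with $\Sigma$. So $G$ is the fundamental group of a graph of groups with vertex groups $V$ and $B$, and with two edges carrying the groups $Z$ and $U$.

\begin{Lemma}\label{lemma:torsion in G}
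Every non-trivial finite subgroup of $G$ is conjugate to $P$, and $N_GP = S \times P$. There is a cocompact $3$-dimensional model for $\uE G$.
\end{Lemma}
\begin{proof}
A finite subgroup fixes a vertex of the Bass--Serre tree. As $V$ is torsion-free, it is conjugate into $B = (S \times P) * T_0$ and hence into $P$. The edge groups are torsion-free, so $P$ fixes exactly one vertex. Thus $N_GP = N_BP = S \times P$.

For a graph of groups, a classifying space for proper actions is obtained from those of the vertex groups by attaching cylinders on those of the edge groups \cite[Theorem 4.7]{Lueck}. This gives a cocompact $2$-dimensional model for $B$. The groups $V$, $Z$ and $U$ have finite $2$-dimensional classifying spaces, so a second application gives the model for $G$.
\end{proof}

The projection $B \to P$ extends to a retraction $G \to P$ which is trivial on $V$ and on $g$. Its kernel $N$ has index $p$, and is torsion-free by Lemma \ref{lemma:torsion in G}. For $j \in \ZZ/p$ write
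\[ V_j = t^j V t^{-j}, \qquad U_j = t^j U t^{-j}, \qquad g_j = t^j g t^{-j}. \]
The action of $N$ on the Bass--Serre tree of $G$ expresses $N$ as a graph of groups with vertex groups $Z, V_1, \dots, V_p$. There are two edges between $V_j$ and $Z$. The first has group $Z$, included in both vertex groups, and the edges of this kind form a maximal tree. The second has group $U_j$ and stable letter $g_j$, where $g_j U_j g_j^{-1} = T_j$.

Conjugation by $t^j$ fixes $S$ and permutes the $T_k$, respecting their identifications with $\Sigma$. So Lemma \ref{lemma:relation} holds for $V_j$ and its subgroups
\begin{equation}\label{eq:surfaces}
S, \ T_1, \dots, T_p, \ U_j.
\end{equation}

\begin{Prop}\label{prop:vcd}
$\cd N = 2$.
\end{Prop}
\begin{proof}
Let $M$ be any $\ZZ N$-module. The vertex groups have dimension two, so the Mayer--Vietoris sequence \cite[VII.9]{Brown} identifies $H_3(N,M)$ with the kernel of
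\[ \bigoplus_j \big( H_2(Z,M) \oplus H_2(U_j,M) \big) \longrightarrow \Big( \bigoplus_j H_2(V_j,M) \Big) \oplus H_2(Z,M). \]
Since $Z$ is a free product, $H_2(Z,M) = M^S \oplus \bigoplus_k M^{T_k}$. The $j$th summand on the left thus has one coordinate for each of the groups \eqref{eq:surfaces}.

Take an element of the kernel. Its image in $H_2(V_j,M)$ is zero, so by Lemma \ref{lemma:relation} all its coordinates in the $j$th summand are equal to a single element $x_j \in M^{V_j}$. Put $x = \sum_j x_j$. Up to an overall sign, the image in $H_2(Z,M)$ has coordinates
\[ x \in M^S \qquad \text{and} \qquad x + g_k x_k \in M^{T_k} \quad (k \in \ZZ/p). \]
These all vanish, so every $x_k$ is zero.

We have shown that $H_3(N,-) = 0$, so the second syzygy in a free resolution of $\ZZ$ over $\ZZ N$ is flat. The graph of groups provides a finite classifying space for $N$, so this syzygy can be taken finitely presented, and it is then projective. Hence $\cd N \le 2$, with equality since $S \le N$.
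\end{proof}

Choose non-zero elements $\lambda_j \in \KK$, for $j \in \ZZ/p$, with $\sum_j \lambda_j = -1$. Let $L$ be the one-dimensional $\KK N$-module on which the vertex groups act trivially and the stable letter $g_j$ acts as $\lambda_j^{-1}$.

\begin{Prop}\label{prop:class}
If $X$ is a model for $\uE G$ then
\[ H_3 \big( C_*(X,X^\sing;\KK) \otimes_{\KK N} L \big) \neq 0. \]
\end{Prop}
\begin{proof}
The groups \eqref{eq:surfaces} act trivially on $L = \KK$. Let $[S]$, $[T_k]$ and $[U_j]$ be the images in $H_2(N,L)$ of their fundamental classes with coefficient $1$. Conjugation by $g_j$ gives $[U_j] = \lambda_j^{-1}[T_j]$, so Lemma \ref{lemma:relation} for $V_j$ gives
\[ [S] + \sum_k [T_k] + \lambda_j^{-1}[T_j] = 0. \]
Multiply by $\lambda_j$ and sum over $j$. Since $\sum_j \lambda_j = -1$, the classes $[T_k]$ cancel and we find $[S] = 0$. In other words, $\KK \cong H_2(S,L) \to H_2(N,L)$ is the zero map.

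By Lemma \ref{lemma:torsion in G}, $X^\sing$ is the disjoint union of the fixed sets of the conjugates of $P$. As $G = NP$ and $N \cap N_GP = S$, it is isomorphic as an $N$-complex to $N \times_S X^P$. Both $X$ and $X^P$ are contractible and $N$ acts freely. The long exact sequence of the pair therefore contains
\[ H_3 \big( C_*(X,X^\sing;\KK) \otimes_{\KK N} L \big) \longrightarrow H_2(S,L) \longrightarrow H_2(N,L), \]
where the second map is induced by inclusion. So the first map is onto $\KK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:brown}]
Put $r = m-d$ and $s = 3d-2m$, so that $r,s \ge 0$, $d = 2r+s$ and $m = 3r+s$. Let
\[ \Gamma = G^r \times \ZZ^s \qquad \text{and} \qquad \Lambda = N^r \times \ZZ^s. \]
The subgroup $\Lambda$ has finite index in $\Gamma$. We have $\cd \Lambda \le d$ by Proposition \ref{prop:vcd}, with equality because $\Lambda$ contains $S^r \times \ZZ^s$, the fundamental group of a closed aspherical $d$-manifold. So $\vcd \Gamma = d$, and this equals $\Mcd \Gamma$ by \cite{MPN}.

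Let $X$ be the model of Lemma \ref{lemma:torsion in G}. Then $X_\Gamma = X^r \times \mathbb R^s$ is a cocompact $m$-dimensional model for $\uE\Gamma$, so $n_\Gamma \le m$. A point of $X_\Gamma$ is singular exactly when one of its first $r$ coordinates is, so
\[ C_*(X_\Gamma, X_\Gamma^\sing;\KK) \cong C_*(X,X^\sing;\KK)^{\otimes r} \otimes C_*(\mathbb R^s;\KK). \]
Regard $L^{\otimes r}$ as a $\KK\Lambda$-module, with $\ZZ^s$ acting trivially. Proposition \ref{prop:class} and the K\"unneth formula over $\KK$ give
\[ H_m \big( C_*(X_\Gamma, X_\Gamma^\sing;\KK) \otimes_{\KK\Lambda} L^{\otimes r} \big) \neq 0. \]
Every finite subgroup of $\Gamma$ is a $p$-group. By Lemma \ref{lemma:smith}, the same non-vanishing holds with $X_\Gamma$ replaced by any finite dimensional $\FF_p$-acyclic proper $\Gamma$-CW-complex $Y$. So $Y$ has cells of dimension $m$, and in particular $n_\Gamma \ge m$.
\end{proof}

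\section{Closure Properties}\label{section:closure}

The next proof adapts Serre's argument for overgroups of finite index \cite[VIII.3.1]{Brown}. Tensor induction of chain complexes need not preserve chain homotopies, so we follow Dold and Puppe \cite{DP} and work with simplicial modules. We use Gandini's result that if $\Fincd N \le n$, then $\ZZ$ has a $\Fin$-split resolution of length $n$ by permutation $\ZZ N$-modules with finite stabilisers \cite[Lemma 3.4]{Gan}.

\begin{Prop}\label{prop:finite index}
If $N$ is a normal subgroup of finite index $k$ in a group $G$, then $\Fincd G \le k \cdot \Fincd N$.
\end{Prop}
\begin{proof}
Suppose that $\Fincd N = n < \infty$ and let $P_*$ be a resolution as above. Under the Dold--Kan correspondence \cite[Theorem 8.4.1]{Weibel}, $P_*$ gives a simplicial $\ZZ N$-module $A$ with
\[ A_q = \bigoplus_{[q] \twoheadrightarrow [j]} P_j, \]
the sum being over order preserving surjections. Apply tensor induction in each degree, to obtain a simplicial $\ZZ G$-module $A'$ with
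\[ A'_q = \bigotimes_{xN \in G/N} xA_q. \]
This is a permutation module. Its stabilisers meet $N$ in finite groups, and so are finite. The terms of the normalised chain complex $P'_*$ of $A'$ are summands of the $A'_q$, and are therefore $\Fin$-projective.

A surjection $[q] \to [j]$ with $j \le n$ separates at most $n$ of the $q$ pairs $\{u,u+1\}$. If $q > kn$, then for any $k$ such surjections there is a pair which none of them separates. Hence $A'_q$ is spanned by degenerate elements, and $P'_q = 0$.

Let $H \le G$ be finite. Grouping the tensor factors by $H$-orbits in $G/N$, the restriction of $A'$ to $H$ is a tensor product of simplicial modules, each tensor induced from the restriction of some $xA$ to $H \cap N$. Since $P_*$ is $\Fin$-split and the Dold--Kan correspondence preserves homotopies, each augmentation $xA \to \ZZ$ is a simplicial homotopy equivalence over $H \cap N$. Any functor applied degreewise, additive or not, preserves simplicial homotopies. So $A' \to \ZZ$ is a homotopy equivalence over $H$. Thus $P'_*$ is a $\Fin$-split resolution of $\ZZ$ of length at most $kn$.
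\end{proof}

\begin{Theorem}\label{thm:extensions}
For every extension $1 \to N \to G \to Q \to 1$,
\[ \Fincd G \le \Fincd N + \Fincd Q. \]
The same holds for $\Hcd$ and $\Mcd$.
\end{Theorem}
\begin{proof}
We may assume that $n = \Fincd N$ and $q = \Fincd Q$ are finite. By \cite[Corollary 4.2]{SJG2}, the inequality holds for every extension whose middle group has finite $\Fincd$. If $H \le G$ is the preimage of a finite subgroup of $Q$, then $\Fincd H$ is finite by Proposition \ref{prop:finite index}, and so $\Fincd H \le n$. Inducing up to $G$, the module $\ZZ[G/H]$ has a $\Fin$-split resolution by $\Fin$-projectives of length at most $n$.

Take a $\Fin$-split resolution of $\ZZ$ of length $q$ by permutation $\ZZ Q$-modules with finite stabilisers. Viewed over $G$ it is still $\Fin$-split, and its terms are direct sums of modules $\ZZ[G/H]$ of the kind just considered. Dimension shifting in $\Fin$-cohomology gives $\Fincd G \le n+q$. The last statement follows from Theorem \ref{thm:main}.
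\end{proof}

\end{document}
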